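# Motivic square roots: lifting local systems of geometric origin, and a Kuga–Satake motive for every even-dimensional variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local system with determinant of finite order is of geometric origin as soon as its endomorphism local system is. We prove this in all dimensions and characteristics, using Hecke eigensheaves. It answers a question of Drinfeld about Lysenko's square roots of central $L$-values. We deduce that Serre's lifting problem for motivic Galois groups is invariant under deformation. Using algebraic cobordism, we then show that the spin representation of the middle cohomology of every smooth projective complex variety of even dimension is a motive.

## 1. Introduction

Let $k$ be an algebraically closed field. Sheaves are either $\overline{\mathbb Q}_\ell$-sheaves with $\ell\ne\operatorname{char}k$ or, when $k\subset\mathbb C$, sheaves of complex vector spaces in the analytic topology (the *Betti setting*). We write $\mathbf 1$ for the constant sheaf.

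A local system on a smooth connected variety $S$ is *geometric*, or of geometric origin, if its pullback along some dominant map $S'\to S$ is a direct summand of $\bigoplus_aR^af_*\mathbf 1$ with $f:Z\to S'$ smooth and projective. In characteristic zero one can take $S'$ open in $S$. For an algebraic group $H$, an $H$-local system is geometric if all its associated local systems are.

### The questions

Let $E$ be an $\mathrm{SL}_2$-local system on a smooth projective curve $X$, with $\operatorname{char}k\ne2$. Let $\mathrm{RCov}^d$ be the stack of double covers of $X$ branched at $d>0$ points. It carries an orthogonal local system $\mathbb H_E$ with fibres $H^1(X,E\otimes\mathcal E_0)$, where $\mathcal E_0$ is the quadratic character of the cover. The exterior algebra $CL^d_E=\wedge^\bullet\mathbb H_E$ geometrizes the central values of the quadratic twists of the $L$-function of $E$.

Lysenko [Ly, Conjecture 3] conjectures that $CL^d_E$ has a tensor square root, which should be the Whittaker sheaf for $\widetilde{\mathrm{SL}}_2$. He records Drinfeld's question [Ly, §0.1]: *if $E$ is of motivic origin, is this square root also of motivic origin?*

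The square root is a spin representation, so this is a lifting problem along $\mathrm{Spin}\to\mathrm{SO}$. It is a relative case of a question of Serre [Se, §8], sharpened to a conjecture by Patrikis [P1, §4.3]. If $\widetilde H\to H$ is surjective with kernel a central torus, does every homomorphism from the motivic Galois group to $H$ lift to $\widetilde H$? In general a lift cannot be obtained from the given motive by tensor operations, so new varieties must be found.

### Previous results

The classical case is the Kuga–Satake construction for K3 surfaces [KuS, D1]. André showed that it is motivated, and treated hyperkähler varieties [An1, An2]. Deligne showed that abelian varieties cannot play the same role for general surfaces of large degree in $\mathbb P^3$ [D1].

Patrikis solved the lifting problem for abelian motives [P1]. He also obtained lifts for certain families coming from middle convolution [P2] and for Yun's rigid local systems [P3]. Færgeman [Fa] proves geometric origin for irreducible rigid $G$-local systems on complex curves with quasi-unipotent monodromy and finite-order abelianization, which covers their lifts. The results known to me all rely on abelian varieties or on rigidity.

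### New results

**Theorem A.** *Let $E$ be a local system on a smooth connected variety over $k$, with determinant of finite order. If $\operatorname{End}E$ is geometric, then $E$ is geometric.*

*Consequently, if $\widetilde H\to H$ is a homomorphism of linear algebraic groups with finite kernel, an $\widetilde H$-local system is geometric whenever the induced $H$-local system is. In particular, every tensor root of a geometric local system is geometric.*

For example, the half-spin local systems on Shimura varieties of type $D_n^{\mathbb H}$ are geometric, because the adjoint local system comes from an abelian scheme. For $n\geq5$ they do not themselves come from abelian schemes [D2].

**Corollary B (Drinfeld's question).** *For every $\mathrm{SL}_2$-local system $E$ on $X$ and every $d>0$, there is a self-dual local system $\mathcal S$ on $\mathrm{RCov}^d$ with $\mathcal S^{\otimes2}\cong CL^d_E$. If $E$ is geometric, then every such $\mathcal S$ is geometric on each connected étale chart.*

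**Theorem C.** *Let $k\subset\mathbb C$. In a family of pure motives with $H$-structure over a connected curve, if Serre's lifting problem is solvable for one member, it is solvable for every member and for the limit motives at unipotent degenerations.*

The precise statement is Theorem 6.1.

**Theorem D.** *Let $k\subset\mathbb C$, and let $G_k$ be the Galois group of André's motives over $k$ with rational coefficients. Let $Y$ be any smooth projective $k$-variety of dimension $2m$, and let $V_Y=H^{2m}(Y,\mathbb Q(m))$ with its intersection form. Then $G_k\to\mathrm O(V_Y)$ has image in $\mathrm{SO}(V_Y)$ and lifts over $\mathbb Q$ to*
$$G_k\longrightarrow\mathrm{GSpin}(V_Y).$$
*Thus the Clifford algebra of $V_Y$, under left multiplication, is the Betti realization of a pure motive $\mathrm{KS}(Y)$. Clifford multiplication $V_Y\hookrightarrow\operatorname{End}\mathrm{KS}(Y)$ is a morphism of motives. After a Tate twist, $\mathrm{KS}(Y)$ has Hodge polynomial*
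$$2^{\dim V_Y}\prod_{p\ge1}\Big(\frac{u^p+v^p}{2}\Big)^{h^{m+p,m-p}(Y)}.$$

For a surface, $\mathrm{KS}(Y)$ has weight $p_g$, and $p_g=1$ gives the classical construction. To my knowledge the theorem is new already for a general quintic surface.

Three things are not claimed. We do not settle Serre's question for an arbitrary isolated motive. The correspondences in Theorem D are motivated, and are not shown to be algebraic. We do not identify $\mathcal S$ with the Whittaker coefficient of a metaplectic eigensheaf, which is the other part of Lysenko's conjecture.

### Method

We show that the Hecke eigensheaf of $E$ can be built from $\operatorname{End}E$ by sheaf operations. The obstruction to doing so is an ind-constructible complex with zero costalks at closed points. A microlocal argument shows that it has nilpotent singular support, and this forces it to vanish. One Hecke operator then recovers $E$.

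The use of eigensheaves to produce motives comes from Yun, Patrikis [P3] and Færgeman [Fa]. The microlocal argument adapts the proof in [AGKRRV] that Hecke-lisse sheaves have nilpotent singular support. Degenerating to a nodal curve to reach tame ramification is a familiar device, used for instance in Nadler and Yun's automorphic gluing.

## 2. Preliminaries

Write $D(Y)$ for the bounded constructible derived category. In the Betti setting, stratifications are required to be **defined over $k$**. Functors are derived.

We use the following standard facts, due to Deligne and Grothendieck. Geometric local systems are semisimple and are stable under sums, tensor products, duals and subquotients. Their algebraic monodromy groups have semisimple identity component. Their local monodromy on a curve is quasi-unipotent.

An irreducible local system $E$ on a smooth connected $S$ *occurs* in $F\in D(S)$ if, on a dense open subset, it is a subquotient of a cohomology sheaf of $F$. If $E$ occurs in an object of a thick subcategory, it occurs in one of the generators.

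Let $\mathcal T(Y)\subset D(Y)$ be the thick subcategory generated by the $f_!\mathbf 1$, for all morphisms of varieties $f:Z\to Y$.

**Lemma 2.1.**

1. *$\mathcal T$ is stable under $f^*$, $f_!$, $\otimes$, and nearby cycles in proper families.*
2. *Geometric local systems lie in $\mathcal T$.*
3. *An irreducible local system occurring in an object of $\mathcal T$ is geometric.*

*Proof.* Stability under $f^*$, $f_!$ and $\otimes$ follows from base change and the Künneth formula.

For nearby cycles, use alterations [dJ] and induction on dimension. They show that $\mathcal T$ of the geometric generic fibre is generated by objects $f_*\mathbf 1$, where $f$ is a proper map from a scheme that is strictly semistable over a finite extension of the base. Nearby cycles commute with $f_*$. On a strictly semistable scheme, the cohomology sheaves of $\Psi\mathbf 1$ are constant on strata. This proves (1).

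Let $E$ be irreducible and geometric on $S$. Compactifying and altering a family that realizes it gives a proper map $f:Z\to S$, with $Z$ smooth, such that $E$ occurs in $f_*\mathbf 1$. By the decomposition theorem [BBD], a shift of $E$ is a summand of $f_*\mathbf 1$. This proves (2).

For (3), apply alterations and induction on dimension over the geometric generic point of $S$. After a generically finite dominant base change, a given object of $\mathcal T(S)$ lies in the thick subcategory generated by the $f_*\mathbf 1$ with $f$ smooth and projective. An irreducible local system remains semisimple after this base change, and (3) follows. ∎

Now let $A$ be a local system on a smooth curve $U$. Let $\mathcal C_A(Y)\subset D(Y)$ be the thick subcategory generated by the objects
$$f_!(g_1^*A\otimes\dots\otimes g_m^*A),\qquad f:Z\to Y,\quad g_j:Z\to U,\quad m\ge0.\tag{1}$$
The categories $\mathcal C_A$ contain $\mathcal T$ and are stable under $f^*$, $f_!$ and $\otimes$. If $A$ is geometric, then $\mathcal C_A=\mathcal T$.

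The main step is the following theorem. It makes no assumption of geometric origin.

**Theorem 2.2 (Reconstruction).** *Let $U$ be a dense open subset of a smooth projective connected curve $X$ of genus at least $2$. Let $E$ be an irreducible local system on $U$ with trivial determinant and unipotent local monodromy. Put $A=\operatorname{End}E$. Then $E$ occurs in an object of $\mathcal C_A(U)$.*

## 3. Reconstruction on a projective curve

In this section $U=X$, we are in the Betti setting, and $k\subset\mathbb C$ is **countable**. Put $n=\operatorname{rank}E$ and $\mathcal C=\mathcal C_A$.

### 3.1. Hecke correspondences

Let $\mathrm{Bun}$ be the stack of rank $n$ bundles on $X$. A covector at $M$ is a Higgs field $\theta\in H^0(X,\mathcal End\,M\otimes\Omega_X)$. The nilpotent Higgs fields form a closed substack $\mathrm{Nilp}\subset T^*\mathrm{Bun}$, of dimension $\dim\mathrm{Bun}$ [La].

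For $1\le i\le n$ and $r\ge1$, let $\mathcal H^{i,r}$ classify a point $x\in X$ and a chain of bundles $M_0\supset\dots\supset M_r$ in which each quotient has length $i$ and is killed by the maximal ideal at $x$. Define
$$p=M_0:\mathcal H^{i,r}\to\mathrm{Bun},\qquad q=(x,M_r):\mathcal H^{i,r}\to X\times\mathrm{Bun}.$$
The map $p$ is smooth, and $q$ is smooth and projective.

Our input from geometric Langlands is the following.

**Theorem 3.1** (Frenkel–Gaitsgory–Vilonen [FGV, §1], Gaitsgory [Ga]). *There is a nonzero perverse sheaf $\mathrm{Aut}$ on $\mathrm{Bun}$ such that, up to shift,*
$$q_*p^*\mathrm{Aut}\cong(\wedge^iE)^{\otimes r}\boxtimes\mathrm{Aut}\quad\text{for all }i,r.\tag{2}$$

The cited statement is the case $r=1$; the general case follows by iteration and the projection formula. In characteristic zero the cited papers produce a $D$-module. It has regular singularities and singular support in $\mathrm{Nilp}$ by [AGKRRV, §§14, 16] (see also [GR]), so it gives a Betti perverse sheaf. This sheaf is constructible over $k$ because the components of $\mathrm{Nilp}$ are defined over $k$.

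We recall the standard cotangent computation.

**Lemma 3.2.** *At a point $(x,M_\bullet)$ of $\mathcal H^{i,r}$, one has $p^*\theta=q^*(\xi,\theta')$ if and only if $\theta=\theta'$ away from $x$, this field preserves every $M_j$, and*
$$\xi=\pm\sum_{j=1}^r\operatorname{tr}(\theta_x\mid M_{j-1}/M_j)\in T_x^*X.$$
*The sign depends only on conventions.*

*Proof.* First take $r=1$. With $x$ fixed, first-order deformations are given by $H^1(\mathcal End\,M_0\cap\mathcal End\,M_1)$. The dual space is $H^0((\mathcal End\,M_0+\mathcal End\,M_1)\otimes\Omega_X)$, and $p^*,q^*$ are the two inclusions. So the covectors agree in these directions exactly when $\theta=\theta'$.

For the remaining direction, choose a local coordinate $t$ and write locally $M_1=(te+1-e)M_0$, where $e$ is a constant idempotent of rank $i$. Move $x$ by replacing $t$ with $t-\epsilon$, keeping $M_0$ fixed. The resulting deformation of $M_1$ has cocycle $\pm e/t$. Its pairing with $\theta$ is $\pm\operatorname{Res}\operatorname{tr}(e\theta/t)$, which is the stated trace.

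In general, $\mathcal H^{i,r}$ is an iterated fibre product of copies of $\mathcal H^{i,1}$ along smooth maps to $X\times\mathrm{Bun}$. On such a fibre product, covectors from the two factors agree exactly when they come from a common covector on the base. Induction on $r$ finishes the proof. ∎

### 3.2. The obstruction

For a quasi-compact open substack $B\subset\mathrm{Bun}$, let $\mathcal C(B)$ consist of the complexes whose pullback to every variety lies in $\mathcal C$.

Let $Y$ be a variety or such a stack, and regard $D(Y)$ as a stable $\infty$-category. The inclusion $\operatorname{Ind}\mathcal C(Y)\subset\operatorname{Ind}D(Y)$ has a right adjoint. So every $F$ sits in a unique triangle
$$RF\to F\to NF,\qquad RF\in\operatorname{Ind}\mathcal C(Y),\quad\operatorname{Hom}(\mathcal C(Y),NF)=0.$$
We extend all functors to ind-objects by continuity. The functor $N$ has three properties.

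**(N1)** If $F\in D(Y)$ and $NF=0$, then $F\in\mathcal C(Y)$. Indeed, $F$ is compact, so it is a retract of an object of $\mathcal C(Y)$.

**(N2)** If $Y$ is a variety and $y\in Y(k)$, then $i_y^!NF=0$. This holds because $i_{y*}\mathbf 1\in\mathcal C(Y)$.

**(N3)** $N$ commutes with smooth pullback (from a stack to a chart or an open substack, or between varieties), with proper pushforward of varieties, and with tensoring by the pullback of a summand of $A^{\otimes m}$. Indeed, each of these functors preserves $\mathcal C$ and has a left adjoint preserving $\mathcal C$; for the last one, use $A^\vee\cong A$. Each therefore preserves both $\operatorname{Ind}\mathcal C$ and its right orthogonal.

Put $\mathcal N_B=N(\mathrm{Aut}|_B)$. We will show that its pullback to every chart vanishes.

Since $\det E$ is trivial, $E^{\otimes n}\cong E^{\otimes n}\otimes\wedge^nE^\vee$ is a summand of $A^{\otimes n}$. Hence
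$$L_i=(\wedge^iE)^{\otimes n}$$
is a summand of $A^{\otimes ni}$.

Let $v:Y\to B$ be a smooth chart and put $Z=\mathcal H^{i,n}\times_{X\times\mathrm{Bun}}(X\times Y)$. Write $q:Z\to X\times Y$ for the projection, and enlarge $B$ so that it contains $p(Z)$. By (2) and (N3), up to shift,
$$q_*p^*\mathcal N_B\cong L_i\boxtimes v^*\mathcal N_B.\tag{3}$$

### 3.3. The obstruction has nilpotent singular support

Perverse sheaves have finite length, so each ind-perverse sheaf ${}^pH^j\mathcal N_B$ is the filtered union of its perverse subsheaves. Call $\Lambda\subset T^*B$ a *characteristic component* of $\mathcal N_B$ if it is an irreducible component of $SS(P)$ for one of these subsheaves $P$. When $B$ is enlarged, the closure of $\Lambda$ remains a characteristic component.

We use two standard facts about vanishing cycles $\phi_h$ at a point $z$ with $h(z)=0$ [KS, §§8.6, 9.5; Gi].

- **(V1)** If $dh_z\notin SS(F)$, then $\phi_h(F)_z=0$.
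- **(V2)** Suppose $P$ is perverse and $dh_z$ is an isolated point of the intersection of $SS(P)$ with the graph of $dh$. Then $\phi_h(P)_z$, perversely normalized, is concentrated in degree zero and is nonzero. Its dimension is the local intersection number of the graph with the characteristic cycle.

**Proposition 3.3.** *Every characteristic component $\Lambda$ of $\mathcal N_B$ is contained in $\mathrm{Nilp}$.*

*Proof.* Suppose not. Since $k$ is countable, there is a complex point $(M_0,\theta)$ over the generic point of the $k$-stack $\Lambda$. The field $\theta$ is not nilpotent. All singular supports are defined over $k$ and have pure dimension $\dim\Lambda$. Therefore:

$(*)$ Near $(M_0,\theta)$, the singular support of any perverse sheaf in $D(B)$ is either empty or equal to $\Lambda$.

*Step 1: an isolated Hecke modification.* Choose $x\in X(\mathbb C)$ at which $\theta_x$ has a nonzero eigenvalue $\lambda\in T_x^*X$, and let $i$ be its multiplicity. By Hensel's lemma, on the formal disc at $x$ there is a $\theta$-stable decomposition $M_0=M'\oplus M''$, with $M'_x$ the generalized $\lambda$-eigenspace. With $t$ a local coordinate, put
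$$M_j=t^jM'\oplus M''\qquad(0\le j\le n).$$

Choose a chart $v:Y\to\mathrm{Bun}$ over $k$ and a complex point $y$ over $M_n$. Enlarge $B$ and form $Z$ as in (3). The chain $M_\bullet$ is a point $z\in Z(\mathbb C)$ over $w=(x,y)$. By Lemma 3.2, at $z$ we have
$$p^*\theta=q^*\eta,\qquad\eta=(\pm ni\lambda,\,v^*\theta)\in T^*_w(X\times Y).$$
The $X$-component of $\eta$ is nonzero.

Let $\Sigma\subset q^{-1}(w)$ be the closed set of points at which $q^*\eta$ is the pullback of a covector under $p$. By Lemma 3.2, its points are $\theta$-stable chains ending in $M_n$.

We claim that $z$ is isolated in $\Sigma$. The characteristic polynomial of $\theta_x$ on each quotient of such a chain divides a fixed polynomial, so it is locally constant on $\Sigma$. Near $z$, all the quotients therefore have $\lambda$ as their only eigenvalue. Every $\theta$-stable lattice is the sum of its two Hensel components. It follows that each step of the chain leaves the second component unchanged and multiplies the first, which has rank $i$, by $t$. So the chain is $M_\bullet$.

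*Step 2: a test function.* Let $\Lambda_Z=Z\times_B\Lambda\subset T^*Z$. Let $\Lambda'\subset T^*(X\times Y)$ be the set of covectors whose pullback under $q$ lies in $\Lambda_Z$ at some point. It is closed, conic and isotropic [KS, Proposition 8.3.11], so $\dim\Lambda'\le\dim(X\times Y)$.

There is a function $u$ near $w$, with complex coefficients, such that $u(w)=0$, $du_w=\eta$, and the graph of $du$ meets $\Lambda'$ only over $w$. To see this, take $u=l+Q$ in étale coordinates centred at $w$, with $l$ the prescribed linear form and $Q$ a quadratic form. At each $w'\ne w$, the affine map $Q\mapsto du_{w'}$ is surjective. So the set of pairs $(w',Q)$ with $w'\neq w$ and $du_{w'}\in\Lambda'$ has dimension at most that of the space of quadratic forms. For general $Q$ there are only finitely many such $w'$, and we remove them.

Put $h=u\circ q$. Every point at which $dh$ lies in $\Lambda_Z$ belongs to $\Sigma$. By Step 1, $z$ is isolated among these points.

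*Step 3: the contradiction.* For $F\in D(B)$ define $\mu(F)=\phi_h(p^*F)_z$. By $(*)$, (V1) and (V2), the functor $\mu$ is $t$-exact after a fixed shift. It is nonzero on every perverse sheaf whose singular support contains $\Lambda$. Thus $H^j\mu(\mathcal N_B)=\mu({}^pH^j\mathcal N_B)$, and since $\Lambda$ is a characteristic component,
$$\mu(\mathcal N_B)\ne0.$$

On the other hand, proper base change gives
$$\phi_u(q_*p^*F)_w=R\Gamma\big(q^{-1}(w),\phi_h(p^*F)\big).$$
By (V1), the complex on $q^{-1}(w)$ is supported on $\Sigma$. Since $z$ is isolated in $\Sigma$, the complex $\mu(F)$ is a direct summand of $\phi_u(q_*p^*F)_w$, functorially in $F$. This persists for ind-objects. By (3), a shift of $\mu(\mathcal N_B)$ is a summand of
$$\phi_u(L_i\boxtimes v^*\mathcal N_B)_w.$$
This complex vanishes by (V1): for every $G\in D(Y)$, the covectors in $SS(L_i\boxtimes G)$ have zero $X$-component, and $\eta$ does not. This is a contradiction. ∎

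### 3.4. The obstruction vanishes

Fix a chart $v:Y\to B$ and put $\mathcal F=v^*\mathcal N_B=N(v^*\mathrm{Aut})$. Since $\dim\mathrm{Nilp}=\dim\mathrm{Bun}$, Proposition 3.3 shows that only finitely many conormal varieties $\overline{T^*_WY}$ appear in the singular supports of the perverse subsheaves of the ${}^pH^j\mathcal F$.

Suppose that at least one appears. Choose one for which the closed irreducible set $W$ is maximal. Choose a smooth point $y\in W(k)$ lying on none of the other sets $W$. Near $y$, each of these perverse subsheaves is a shifted local system on $W$. So $i_y^![\dim W]$ is exact on them, and is nonzero on at least one.

Consider the spectral sequence
$$H^a\big(i_y^!\,{}^pH^b\mathcal F\big)\Longrightarrow H^{a+b}(i_y^!\mathcal F).$$
It is a filtered colimit of spectral sequences with $0\le a\le\dim Y$, so it converges. Its only nonzero column is $a=\dim W$. Hence $i_y^!\mathcal F\ne0$, contradicting (N2).

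So all ${}^pH^j\mathcal F$ vanish. For each $G\in D(Y)$, the functor $R\mathrm{Hom}(G,-)$ has bounded amplitude, so the analogous spectral sequence gives $R\mathrm{Hom}(G,\mathcal F)=0$. Thus $\mathcal F=0$. By (N1), **the pullback of $\mathrm{Aut}$ to every smooth chart lies in $\mathcal C$.**

Now use (2) with $i=r=1$. The base change of $\mathcal H^{1,1}$ to $X\times Y$ is itself a smooth chart of $\mathrm{Bun}$ via $p$. Therefore
$$E\boxtimes v^*\mathrm{Aut}\in\mathcal C(X\times Y).$$
Choose $Y$ and $y\in Y(k)$ so that the stalk of $v^*\mathrm{Aut}$ at $y$ is nonzero. Restricting to $X\times\{y\}$ and taking a summand gives $E\in\mathcal C(X)$. This proves Theorem 2.2 in the present case. ∎

## 4. Reconstruction in general

### 4.1. Open curves in the Betti setting

Keep $k\subset\mathbb C$ countable, and suppose $U\ne X$.

**Doubling.** Let $X_0$ be the stable curve obtained by gluing two copies of $X$ along $X\setminus U$. Choose a projective smoothing $\mathcal X\to T$ over a smooth $k$-curve, with fibre $X_0$ at $0\in T(k)$. In a local coordinate at $0$, choose a short open ray $I$ issuing from $0$ and containing no $k$-point. This is possible because $k$ is countable.

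Let $\mathcal X^+$ be the preimage of $I\cup\{0\}$ with the nodes removed. It is homotopy equivalent to two copies of $U(\mathbb C)$ joined by cylinders, with the boundary orientations reversed. A unipotent matrix is conjugate to its inverse in $\mathrm{SL}_n(\mathbb C)$. So the two copies of $E$ glue to a local system $E'$ on $\mathcal X^+$ with trivial determinant. It is irreducible on each smooth fibre, and unipotent near each node. Put $A'=\operatorname{End}E'$.

Pick $\tau\in I$ and apply §3 to $\mathcal X_\tau$ over the countable field $\overline{k(\tau)}$. We find maps $f,g_1,\dots,g_m$ over that field such that $E'|_{\mathcal X_\tau}$ occurs in the corresponding object (1). The point $\tau$ is generic in $T$. After replacing $T$ by a finite cover and lifting $I$, these maps spread out over the complement of finitely many $k$-points.

On the fibre power $\mathcal X^{m+1}$ over $T$, put $K=(f,g_1,\dots,g_m)_!\mathbf 1$. Over $I$, put
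$$G=K\otimes\bigotimes_{j=1}^m\mathrm{pr}_j^*A',\qquad F=\mathrm{pr}_{0*}G.$$
Let $\Psi$ denote nearby cycles along $I$: push forward from the preimage of $I$ to that of $I\cup\{0\}$, then restrict to the special fibre. It commutes with proper pushforward, and it gives the usual nearby cycles of $K$. Two claims finish the proof.

**Claim 1: $E$ occurs in $(\Psi F)|_U$.** By generic local acyclicity of $K$ relative to $\mathrm{pr}_0$, there is a horizontal $k$-curve $\mathcal D\subset\mathcal X$ such that $F$ has locally constant cohomology on $\mathcal X_I\setminus\mathcal D$. Since $I$ contains no $k$-point, $\mathcal X_I\setminus\mathcal D\to I$ is a trivial fibre bundle. So $E'$ is a subquotient of a cohomology sheaf of $F$ on all of $\mathcal X_I\setminus\mathcal D$.

A small neighbourhood of a point of $U\setminus\mathcal D$ meets $\mathcal X_I$ in a contractible set. Hence $\Psi$ is exact on local systems there, and $\Psi E'=E$. The claim follows.

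**Claim 2: $\Psi F\in\mathcal C_A(X_0)$.** Partition $X_0^{m+1}$ by requiring each coordinate $j\ge1$ either to equal a given node or to lie in a given copy of $U$. Fix one piece, and let $J$ be the set of indices of the second kind. In a neighbourhood of this piece:

- for $j\in J$, the sheaf $\mathrm{pr}_j^*A'$ extends as a local system across the special fibre;
- for $j\notin J$, it is a successive extension of constant sheaves.

By the projection formula, the restriction of $\Psi G$ to the piece is a successive extension of copies of
$$\Psi K\otimes\bigotimes_{j\in J}\mathrm{pr}_j^*A.$$
By Lemma 2.1, $\Psi K\in\mathcal T$. Thus $\Psi G$, and hence $\Psi F=\mathrm{pr}_{0*}\Psi G$, lies in $\mathcal C_A$. ∎

### 4.2. Other fields and coefficients

In characteristic zero, $U$ descends to a countable algebraically closed field without changing its fundamental group. Embed this field in $\mathbb C$. The comparison theorem and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ reduce Theorem 2.2 to the cases already proved. Here we use that subquotients of continuous representations can be tested on the dense topological fundamental group.

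Suppose $\operatorname{char}k=p>0$. Lift $X$ and the points of $X\setminus U$ to a smooth pointed curve $\mathcal X$ over the Witt vectors $W(k)$, and let $\mathcal U$ be the complement of the sections. The local system $E$ is tame. By Grothendieck's specialization theorem [SGA1, XIII], it lifts to a tame local system $E'$ on $\mathcal U$. On the geometric generic fibre, $E'$ is irreducible, with trivial determinant and unipotent local monodromy.

Apply the characteristic zero case to that fibre. Define $K,G,F$ as in §4.1, extending $A'$ by zero, and let $\Psi$ be étale nearby cycles.

Claim 1 still holds. At the generic point of the special fibre, $\Psi$ takes cohomology of the inertia group of a valuation with divisible value group. This group is pro-$p$, so the functor is exact, and it sends $E'$ to $E$.

Claim 2 holds with the points of $X\setminus U$ in place of the nodes. On the strict henselization of $\mathcal X$ at such a point, with the section removed, $A'$ is a successive extension of constant sheaves by Abhyankar's lemma. Since $K$ vanishes outside $\mathcal U^{m+1}$, the same filtration of $\Psi G$ results.

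This completes the proof of Theorem 2.2. ∎

## 5. Proofs of Theorem A and Corollary B

### Proof of Theorem A

Call the variety $S$. We may replace it by any variety dominating it. In the Betti setting we may also assume $k$ countable.

The monodromy group of $E$ maps with finite kernel onto that of $\operatorname{End}E$. After a finite étale cover it is therefore connected and semisimple. Then $E$ is a sum of irreducible local systems with trivial determinant and geometric endomorphisms, and these stay irreducible on further covers.

**Curves.** We may assume $E$ irreducible. Its local monodromy is quasi-unipotent, because that of $\operatorname{End}E$ is. After a ramified cover, Theorem 2.2 applies. Since $\mathcal C_A=\mathcal T$, Lemma 2.1 shows that $E$ is geometric.

**Higher dimension.** We use induction on $\dim S$. After a generically finite dominant base change, there is a smooth map $\pi:S\to S_1$ whose fibres are geometrically connected curves. By the case of curves, $E$ is geometric on the geometric generic fibre.

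Spread out a family that realizes it, and make further generically finite base changes. We obtain a geometric local system $M$ on $S$ that contains $E$ as a summand on the geometric generic fibre. We may also arrange that $\pi$ has a section $s$ for which $s^*M$ and $s^*\operatorname{End}E$ are geometric. By induction, $s^*E$ is geometric. Hence so is
$$M'=M\oplus\pi^*s^*(E\oplus M).$$

Let $\Gamma$ be the algebraic monodromy group of $E\oplus M'$. By the homotopy sequence, $\Gamma=\Gamma_1\Gamma_2$, where $\Gamma_1$ is the normal subgroup coming from the fibre and $\Gamma_2$ comes from the section.

Suppose that $\gamma_1\gamma_2$ acts trivially on $M'$, with $\gamma_i\in\Gamma_i$. The element $\gamma_1$ acts trivially on $\pi^*s^*(E\oplus M)$, so $\gamma_2$ does too. But $\Gamma_2$ acts on this summand exactly as it acts on $E\oplus M$, so $\gamma_2=1$. Then $\gamma_1$ acts trivially on $M$, hence on $E$, so $\gamma_1=1$.

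Thus $M'$ is a faithful representation of $\Gamma$. So $E$ lies in the Tannakian category generated by $M'$, and is geometric.

**Finite kernels.** Consider an $\widetilde H$-local system whose induced $H$-local system is geometric. After a finite cover, its monodromy group $G$ is connected and semisimple, and the kernel of $G\to H$ is central. For each irreducible representation $E$ of $G$, the determinant is trivial and $\operatorname{End}E$ factors through the image of $G$ in $H$. So $\operatorname{End}E$ is geometric, and therefore $E$ is. The statement on tensor roots is the case $\mathrm{GL}_n\to\mathrm{GL}_{n^r}$. ∎

### Proof of Corollary B

The orthogonal local system $\mathbb H_E$ has even rank $2(2g-2+d)$, where $g$ is the genus of $X$. In even rank, the full spin representation is self-dual and its tensor square is the exterior algebra. So for existence it suffices to lift $\mathbb H_E$ to a $\mathrm{Spin}$-local system. The obstructions are the classes $w_j\in H^j(\mathrm{RCov}^d,\mu_2)$ for $j=1,2$.

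In characteristic zero, these classes can be computed topologically. They do not depend on $E$, because $\operatorname{Hom}(\pi_1X,\mathrm{SL}_2(\mathbb C))$ is connected [Go]. For trivial $E$ we have $\mathbb H_E=\mathbb H\otimes\mathbb C^2$, where $\mathbb H$ is the symplectic local system with fibres $H^1(X,\mathcal E_0)$. The symplectic group is simply connected, so both classes vanish.

In odd characteristic, lift $X$ and $E$ to $W(k)$. Then $\mathbb H_E$ extends over the smooth stack $\mathrm{RCov}^d_{W(k)}$. Over a finite extension of the fraction field, it has an orientation and a spin structure. The orientation extends by normality. Étale locally, the spin structure differs from an integral one by a $\mu_2$-torsor on the generic fibre. After adjoining a square root of a uniformizer, this torsor extends uniquely, by Abhyankar's lemma and purity. So the special fibre has a spin structure.

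Finally, suppose $E$ is geometric. The local system $\mathbb H_E$ is a summand of the relative $H^1$ of the universal double cover with coefficients in $E$. It is semisimple by the decomposition theorem, and so geometric by Lemma 2.1. Hence $CL^d_E$ is geometric, and Theorem A applies to each of its square roots. ∎

## 6. Deformation invariance of Serre's lifting problem

From now on $k\subset\mathbb C$. We use these facts about Nori motives with rational coefficients.

- **(M1)** Nori motives over $k$ form a neutral Tannakian category, with group $\mathcal G_k$. Its semisimple objects are André's motives [Ar, Theorem 6.4.1]. So $G_k$ is the maximal reductive quotient of $\mathcal G_k$.
- **(M2)** Nori motivic sheaves have six operations, compatible with a faithful exact Betti realization [IM, Te]. On a smooth connected variety $U$, those realizing to local systems form a neutral Tannakian category, with group $\mathcal G_U$. It contains $R^af_*\mathbb Q$ for $f$ smooth and projective.
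- **(M3)** The kernel of the surjection $\mathcal G_U\to\mathcal G_k$ is the Zariski closure of the image of $\pi_1(U(\mathbb C))$ [Ja, JT].

Let $C$ be a smooth connected curve, let $c_0,c_1\in C(k)$, and let $j:U\hookrightarrow C$ be a dense open subset. Let $\mathcal G$ be the Tannakian group of the motivic local systems on $U$ whose monodromy at $c_0$ and $c_1$ is unipotent.

We recall Beilinson's construction of the limit at $c=c_0$ or $c_1$. Shrink $U$ and choose a function $t$ that vanishes at $c$ and is invertible on $U$. Let $0\to\mathbb Q\to\mathcal K_t\to\mathbb Q(-1)\to0$ be its Kummer extension, and put
$$\psi_c(\mathbb M)=\varinjlim_r\,H^0i_c^*j_*(\mathbb M\otimes\operatorname{Sym}^r\mathcal K_t).$$
On Betti realizations this system stabilizes and gives the nearby fibre. Multiplication of symmetric powers makes $\psi_c$ an exact tensor functor, as one checks on realizations. In the same way, $\psi_c$ is unchanged by shrinking $U$ or by passing to a finite cover of $C$ with a chosen point over $c$. If $\mathbb M$ extends over $c$, then $\psi_c\mathbb M$ is its fibre.

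After choosing a path to identify fibre functors, $\psi_{c_0}$ and $\psi_{c_1}$ give sections $s_0,s_1:\mathcal G_k\to\mathcal G$. By (M3),
$$\mathcal G=\Pi\rtimes s_0(\mathcal G_k),\tag{4}$$
where $\Pi$ is the Zariski closure of the image of $\pi_1(U(\mathbb C))$.

**Theorem 6.1.** *Let $\widetilde H\to H$ be a surjection of linear algebraic groups over a number field $F$, with kernel a central torus. Let $\rho:\mathcal G\otimes F\to H$ be a homomorphism whose underlying $H$-local system is geometric. If $\rho s_0$ lifts to $\widetilde H$, then so does $\rho s_1$.*

*Proof.* We may shrink $U$ and pass to finite covers. So assume that $U$ is affine and that the algebraic monodromy group $M\subset H$ is connected, hence semisimple. Let $\widetilde M$ be the derived group of its preimage in $\widetilde H$. Then $\widetilde M\to M$ is a central isogeny; call its kernel $Z$.

The group $\pi_1(U(\mathbb C))$ is free, so the monodromy lifts to a homomorphism $r$ into $\widetilde M(\overline{\mathbb Q})$. By Theorem A, $r$ is geometric. After shrinking and a further cover, its composite with a faithful representation is a summand of some $\bigoplus_aR^af_*\overline{\mathbb Q}$ with unipotent monodromy at $c_0$ and $c_1$. Hence $r$ extends to an algebraic homomorphism
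$$r:\Pi_{\overline{\mathbb Q}}\to\widetilde M_{\overline{\mathbb Q}}$$
lifting $\rho|_\Pi$.

Let $\tilde\rho_0$ be a lift of $\rho s_0$. Its image normalizes $\widetilde M$, because the image of $\rho$ normalizes $M$. For $g\in\mathcal G_k(\overline{\mathbb Q})$, the homomorphism
$$r_g(\gamma)=\tilde\rho_0(g)^{-1}\,r\big(s_0(g)\gamma s_0(g)^{-1}\big)\,\tilde\rho_0(g)$$
is another lift of $\rho|_\Pi$ to $\widetilde M$. So is every conjugate of $r$ under $\operatorname{Gal}(\overline{\mathbb Q}/F)$.

Any two such lifts differ by a homomorphism $\pi_1(U(\mathbb C))\to Z(\overline{\mathbb Q})$. There are only finitely many of these homomorphisms, and we pass to a finite étale cover that kills them all. Now $r$ is defined over $F$, and $r_g=r$ for all $g$. By (4), the formula
$$\tilde\rho\big(\gamma\,s_0(g)\big)=r(\gamma)\,\tilde\rho_0(g)$$
defines a homomorphism lifting $\rho$. Then $\tilde\rho s_1$ lifts $\rho s_1$. ∎

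## 7. Proof of Theorem D

### 7.1. An obstruction group

An *orthogonal motive* is a Nori motive $V$ with a nondegenerate symmetric pairing $V\otimes V\to\mathbb Q$. Write $\overline V$ for the same motive with the opposite form. Call $V$ *spin* if $\mathcal G_k\to\mathrm O(V)$ has image in $\mathrm{SO}(V)$ and lifts to $\mathrm{GSpin}(V)$ over $\mathbb Q$.

**Lemma 7.1.**

1. *If two of $V$, $W$, $V\oplus W$ are spin, so is the third.*
2. *If $V$ has a submotive $L$ with $L=L^\perp$, then $V$ is spin.*

*Proof.* (1) All three determinants are trivial. The obstruction to lifting is the central extension of $\mathcal G_k$ by $\mathbb G_m$ pulled back from $\mathrm{GSpin}$. The homomorphism $\mathrm{GSpin}(V)\times\mathrm{GSpin}(W)\to\mathrm{GSpin}(V\oplus W)$ is multiplication on scalars. So the obstruction for $V\oplus W$ is the Baer sum of those for $V$ and $W$.

(2) In the spin module there is a nonzero vector annihilated by $L$, unique up to a scalar. Its stabilizer in $\mathrm{GSpin}(V)$ maps isomorphically onto the stabilizer of $L$ in $\mathrm O(V)$. ∎

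Let $\mathcal W$ be the quotient of the monoid of isometry classes of orthogonal motives by the submonoid of spin ones. It is a group, because $V\oplus\overline V$ is spin by Lemma 7.1(2). By Lemma 7.1(1), $[V]=0$ in $\mathcal W$ exactly when $V$ is spin.

If $L\subset V$ is an isotropic submotive, then
$$[V]=[L^\perp/L],\tag{5}$$
because $L^\perp$ embeds as a Lagrangian in $V\oplus\overline{L^\perp/L}$.

### 7.2. Cobordism invariance

We use the theorem of Levine and Pandharipande [LP], combined with Levine and Morel's computation of the algebraic cobordism of a field [LM].

Let $\pi:\mathcal Y\to\mathbb P^1$ be a morphism from a smooth projective variety, and let $Y_\zeta$ be a smooth fibre. Suppose the fibre over $0$ is a reduced divisor $Y_0=Y_1\cup Y_2$, with $Y_1,Y_2$ smooth and meeting transversally in $D$. Any of $Y_1,Y_2,D$ may be empty. The associated *double point relation* is
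$$[Y_\zeta]=[Y_1]+[Y_2]-[P],\qquad P=\mathbb P(\mathcal O_D\oplus N_{D/Y_1}).$$

**Theorem 7.2** ([LP], [LM]). *The group generated by smooth projective $k$-varieties under disjoint union, modulo double point relations, is the Lazard ring. It is additively generated by products of projective spaces and Milnor hypersurfaces.*

**Proposition 7.3.** *In dimension $2m$, the additive invariant $Y\mapsto[V_Y]\in\mathcal W$ satisfies the double point relations.*

*Proof.* The pullback of $H^{2m}(D)(m)$ is a Lagrangian in $V_P$, so $[V_P]=0$.

Let $\mathbb V=R^{2m}\pi_*\mathbb Q(m)$ over the locus where $\pi$ is smooth. Its monodromy $T$ at $0$ satisfies $(T-1)^2=0$, since $Y_0$ is reduced with normal crossings and has no triple points.

Consider the orthogonal motivic local system $\mathbb V\oplus\overline{V_{Y_\zeta}}$, whose second summand is constant. Its fibre at $\zeta$ is spin. After a cover that makes its monodromy group connected, (4) shows that it is special orthogonal. Theorem 6.1, applied to $\mathrm{GSpin}\to\mathrm{SO}$, shows that its limit at $0$ is spin. Therefore
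$$[V_{Y_\zeta}]=[\psi_0\mathbb V].$$

Give the Nori motive $Q=H^{2m}(Y_0)(m)$ the possibly degenerate form $\int_{Y_1}ab+\int_{Y_2}ab$. Specialization and restriction are morphisms of motives preserving the forms:
$$Q\longrightarrow\psi_0\mathbb V,\qquad Q\longrightarrow V_{Y_1}\oplus V_{Y_2}.$$
Each image contains its own orthogonal complement, for the following reasons.

- The first image is $\ker(T-1)$, by the local invariant cycle theorem. Its orthogonal complement is $\operatorname{im}(T-1)$, and $(T-1)^2=0$.
- Let $i_a:D\to Y_a$ be the inclusions. The second image is the kernel of $i_1^*-i_2^*$, by Mayer–Vietoris. Its orthogonal complement is the image of $(i_{1*},-i_{2*})$. The composite of these two maps is multiplication by $c_1(N_{D/Y_1})+c_1(N_{D/Y_2})$, which is zero.

By (5), both targets have class $[Q/\operatorname{rad}Q]$. Hence $[V_{Y_\zeta}]=[V_{Y_1}]+[V_{Y_2}]$. ∎

### 7.3. Conclusion

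The cohomology of a product of projective spaces and Milnor hypersurfaces is spanned by algebraic cycles. For such a variety, $\mathcal G_k$ acts trivially on $V_Y$, so $[V_Y]=0$. By Theorem 7.2 and Proposition 7.3, $[V_Y]=0$ for every $Y$ of dimension $2m$. So there is a lift $\mathcal G_k\to\mathrm{GSpin}(V_Y)$.

The motive $V_Y$ is semisimple. The unipotent radical of $\mathcal G_k$ therefore maps into the central $\mathbb G_m$, and so maps trivially. By (M1), the lift factors through $G_k$.

Left multiplication on the Clifford algebra now defines the motive $\mathrm{KS}(Y)$. Clifford multiplication is equivariant for $\mathrm{GSpin}(V_Y)$, so it is a morphism of motives.

The Hodge cocharacter of $\mathrm{KS}(Y)$ lifts that of $V_Y$. Up to a common shift, its weights on the Clifford algebra are the sums $\frac12\sum\pm p$, where each $p\geq1$ appears $h^{m+p,m-p}(Y)$ times. All choices of signs have the same multiplicity. The weight cocharacter is scalar, so $\mathrm{KS}(Y)$ has a single weight. Twist so that the smallest Hodge index is zero. Hodge symmetry then gives the stated polynomial. ∎
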